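# Superdiffusive Invariance Principle for two-dimensional Exclusion Processes with Arbitrary Asymmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exclusion processes on $\mathbb Z^2$ whose jump rates are local, coercive, possibly configuration-dependent, and preserve the Bernoulli measures. Let $j$ be the flux. At every density with $j''(\rho)\neq0$, we prove that the stationary density fluctuation field, rescaled by $\sqrt\tau(\log\tau)^{1/3}$ along $j''(\rho)$ and by $\sqrt\tau$ across it, converges in path space to a linear stochastic heat equation. We also obtain the exact $(\log t)^{2/3}$ asymptotics of the diffusivity.

These statements were known for the asymmetric simple exclusion process (ASEP) when its asymmetry is carried by a single line. Our result covers every irreducible finite-range ASEP with drift, and all planar speed-change models of Quastel and Valkó. In this generality the transverse diffusivity is renormalised. For ASEP, it exceeds its bare value exactly when the asymmetry is not carried by a line. At densities with $j''(\rho)=0$, the same proof gives a diffusive limit.

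## 1 Introduction

A driven lattice gas transports its density according to a macroscopic flux $j(\rho)$. Its large-scale fluctuations should depend on the dynamics only through the dimension and a few coefficients. Van Beijeren, Kutner and Spohn [vBKS85] predicted that, when $j''(\rho)\ne0$, the diffusivity grows like $t^{1/3}$ in dimension one, grows like $(\log t)^{2/3}$ in dimension two, and stays bounded in higher dimensions.

For ASEP in dimension $d\ge3$, a fluctuation-dissipation relation [LY97] leads to Gaussian fluctuations on the diffusive scale [CLO01]. In dimension two, superdiffusivity was proved in [LQSY04]. The exponent $2/3$ was found in [Yau04], for Laplace transforms and up to subleading factors. For rates that depend on the configuration, Quastel and Valkó [QV13] bounded the Laplace-transformed diffusivity between $\sqrt{\log}$ and $\log$, and left the Gaussian limit open.

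That limit was first established for regularised Stochastic Burgers Equations (SBE) [CMT25, CKM26]. Moulard [Mou26] then proved the invariance principle and the exact diffusivity asymptotics for ASEP, assuming that the antisymmetric part of the jump kernel is supported on a line. This *uniaxial* assumption excludes, for instance, the North-East TASEP. It is remarked in [Mou26] that two-sided bounds and tightness should persist without it, but convergence is not claimed.

We remove this assumption, and prove the theorem for the whole planar class of [QV13] at every density.

### 1.1 The model

Let $\theta_x$ denote translation by $x$, and set $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$, where $\eta^{x,y}$ is $\eta\in\{0,1\}^{\mathbb Z^2}$ with $\eta_x,\eta_y$ exchanged. The process $\eta(t)$ has generator
$$L=\sum_{x,z\in\mathbb Z^2}(\theta_xc_z)\,\nabla_{x,x+z}.$$
The $c_z\ge0$ are local functions that vanish unless $\eta_0=1,\eta_z=0$, and only finitely many are nonzero. Let $c_z^*(\eta)=(\theta_zc_{-z})(\eta^{0,z})$. We assume:

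- **(A1)** Every Bernoulli product measure $\nu_\rho$ is invariant.
- **(A2)** The set $Z$ of those $z$ for which $c_z+c_z^*>0$ on $\{\eta_0=1,\eta_z=0\}$ generates $\mathbb Z^2$.

The flux is $j(\rho)=\sum_z z\,E_{\nu_\rho}[c_z]$. ASEP is the case $c_z=r(z)\eta_0(1-\eta_z)$ with $r$ irreducible. There $j(\rho)=\rho(1-\rho)\mathfrak w$, where $\mathfrak w=\sum_z z\,r(z)$.

Fix $\rho\in(0,1)$, start the process from $\nu_\rho$, and set
$$\kappa=\sqrt{\rho(1-\rho)},\qquad \sigma_x=\frac{\eta_x-\rho}\kappa,\qquad v=j'(\rho),\qquad \beta=\frac\kappa2|j''(\rho)|.$$
Choose an orthonormal basis $(\mathfrak e,\mathfrak f)$ with $\frac\kappa2j''(\rho)=\beta\mathfrak e$. The scaling matrix is
$$\Sigma_\tau=\sqrt\tau\big((\log\tau)^{1/3}\mathfrak e\mathfrak e^T+\mathfrak f\mathfrak f^T\big)\ \text{ if }\beta>0,\qquad \Sigma_\tau=\sqrt\tau\,\mathrm{Id}\ \text{ if }\beta=0.$$

### 1.2 Main results

Let $S(t,x)=\mathbf E[\sigma_0(0)\sigma_x(t)]$ and $D(t)=t^{-1}\sum_xS(t,x)(x-tv)(x-tv)^T$.

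**Theorem 1.1 (Sharp diffusivity asymptotics).** *As $t\to\infty$, $\Sigma_t^{-1}\,tD(t)\,\Sigma_t^{-1}$ converges to a positive definite matrix $D^{\lim}$. If $j''(\rho)\ne0$, then for some $D_\perp\in(0,\infty)$,*
$$D^{\lim}=d^{\lim}\mathfrak e\mathfrak e^T+D_\perp\mathfrak f\mathfrak f^T,\qquad d^{\lim}=\Big(\frac3{2\pi}\Big)^{2/3}\frac{\beta^{4/3}}{D_\perp^{1/3}}.\tag{1.1}$$

The constant $D_\perp$ is given by a corrector problem (Proposition 3.2). Define
$$Y^\tau_t(\varphi)=(\det\Sigma_\tau)^{-1/2}\sum_x\sigma_x(\tau t)\,\varphi\big(\Sigma_\tau^{-1}(x-\tau tv)\big).$$
Let $Y^{\lim}$ solve $\partial_tY=\frac12\nabla\cdot D^{\lim}\nabla Y+\nabla\cdot(D^{\lim})^{1/2}\vec\xi$, where $\vec\xi$ is a space-time white noise.

**Theorem 1.2 (Invariance principle).** *As $\tau\to\infty$, $Y^\tau$ converges in law in $D(\mathbb R_+,\mathcal S'(\mathbb R^2))$ to $Y^{\lim}$ started from spatial white noise. Moreover, for every bounded continuous functional $F$,*
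$$\int\nu_\rho(d\eta)\,\Big|\mathbf E_\eta[F(Y^\tau)]-\mathbf E^{\lim}_{Y_0^\tau(\eta)}[F(Y^{\lim})]\Big|\to0.\tag{1.2}$$

**Corollary 1.3 (ASEP).** *Consider an irreducible finite-range ASEP with $\mathfrak w\neq0$.*

1. *We have $D_\perp\ge\sum_zr(z)(\mathfrak f\cdot z)^2$, with equality if and only if $r(z)=r(-z)$ for all $z\notin\mathbb R\mathfrak w$.*
2. *The second-class particle $X_t$ satisfies $\Sigma_t^{-1}(X_t-tv)\to\mathcal N(0,D^{\lim})$ in law.*

For ASEP, $\beta=\kappa|\mathfrak w|$. Thus (1.1) agrees with [Mou26] in the uniaxial case, and the formula given there fails for every other kernel. Unlike [Mou26], we give no rate of convergence.

### 1.3 Main novelties and relation with the literature

In general, the transverse current has a nonlinear part whose effect is of order one and comes from the lattice scale. No comparison with the bare SBE can capture it. We remove it first, by a planar version of the fluctuation-dissipation relation of [LY97]. The difficulty is that the graded sector condition fails in dimension two. We prove instead that the sector constant is $O(m)$ on sets of at most $m$ particles and diameter at most $2^m$. Since $\sum1/m=\infty$, this is just enough for a Liouville theorem.

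We then compare the corrected generator with that of the SBE, on functions that vary slowly on a scale $R$ exceeding every power of $\log\tau$. All other interaction terms gain a factor $R^{-1}$, which is why general rates can be handled.

Several ingredients come from earlier work. The Ansatz of Section 5, its flow equation and its contraction estimate are due to [CMT25]. Fourier truncations of it appear in [CKM26]. We prove the version needed here. Transferring the Ansatz to a particle system, and the semigroup argument of Section 6.1, are ideas of [Mou26]. The reduced densities of Lemma 2.2 were used in [LQSY04]. The conjugation by exponential vectors in Section 4 is the coupled-cluster device of many-body theory. The martingale step of Section 6.2 follows [Loy76, Ald89].

**Organisation of the paper.** Section 2 collects the basic estimates. Section 3 constructs the local corrector. Section 4 compares the generators, and Section 5 builds the Ansatz. Section 6 proves Theorem 1.2, and Section 7 proves the other two results.

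**Notations.** Implicit constants may depend on the rates and on $\rho$. We write $e_1,e_2$ for the lattice basis and $b$ for nearest-neighbour bonds. For $k\in(\mathbb R^2)^n$, we set $|k|_\infty=\max_i|k_i|$ and $|a\cdot k|^2=\sum_i(a\cdot k_i)^2$. The Fourier transform is unitary.

## 2 Preliminaries

### 2.1 The generator

We expand $f\in L^2(\nu_\rho)$ as $\sum_Af(A)\sigma_A$, where $\sigma_A=\prod_{x\in A}\sigma_x$ has *degree* $|A|$. We write $f_n$ and $f_{\ge2}$ for its components of the indicated degrees. Let
$$\mathcal D(f)=\sum_b\|\nabla_bf\|^2=\sum_{A,b}\big(f(A^b)-f(A)\big)^2,$$
where $A^b$ is the image of $A$ under the transposition $b$. Different degrees are orthogonal for $\mathcal D$.

Expanding $E[L(fg)]=0$ shows that $L^*$ is the generator with rates $c_z^*$. It satisfies (A1)–(A2) and has flux $-j$. Writing transpositions as products of other transpositions and using (A2) gives
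$$-\langle f,Lf\rangle=\tfrac12\sum_{x,z}E\big[\theta_xc_z\,(\nabla_{x,x+z}f)^2\big]\asymp\mathcal D(f).\tag{2.1}$$

Write $L=\sum_xL_x$, where $L_x=\sum_z\theta_xc_z\nabla_{x,x+z}$ acts on the variables in a box $x+\Lambda$. Then $L\sigma_A$ is a sum of $O(|A|)$ monomials with bounded coefficients. Each is obtained by modifying $A$ inside a box that meets $A$. The same holds for $L^*$. Hence, for some $r_0$,
$$\langle\sigma_{A'},L\sigma_A\rangle\neq0\ \Longrightarrow\ \big||A|-|A'|\big|\le r_0\ \text{ and }\ |\operatorname{diam}A-\operatorname{diam}A'|\le r_0.\tag{2.2}$$
By Schur's test, $L$ is bounded on functions of bounded degree, so Dynkin's formula applies to them.

For a local function $q$, let $[q]_n=\sum_{|A|=n}q(A)$. This is the coefficient of $s^n$ in $E_{\nu_{\rho+\kappa s}}[q]$. In particular $[Lq]_n=0$ for all $n$. The currents $W=\kappa^{-1}\sum_zzc_z$ and $W^*=\kappa^{-1}\sum_zzc_z^*$ satisfy
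$$[W]_1=v,\qquad[W]_2=\beta\mathfrak e,\qquad[W^*]_n=-[W]_n.$$
On linear functions,
$$L\sum_x\phi(x)\sigma_x=\kappa^{-1}\sum_{x,z}\big(\phi(x+z)-\phi(x)\big)\theta_xc_z.\tag{2.3}$$
The degree-one part of (2.3) acts on $\phi$ by a Fourier multiplier, whose real part is given by (2.1). This multiplier is
$$\mathrm i\,v\cdot k-\tfrac12k^TD_0k+O(|k|^3),\qquad D_0=\kappa^{-2}\sum_zE[c_z]\,zz^T.\tag{2.4}$$

### 2.2 Trace and Hardy inequalities

Let $\mathcal X_n$ be the set of $n$-subsets of $\mathbb Z^2$ modulo translations, and $\mathcal X=\bigcup_{n\ge2}\mathcal X_n$. For a function $h$ on $\mathcal X$, put
$$\bar{\mathcal D}(h)=\sum_{A\in\mathcal X}\sum_b\big(h(A^b)-h(A)\big)^2.$$

**Lemma 2.1.** *Let $h$ be a function on $\mathcal X_m$.*

1. *If $m=2$, then $|h(\{0,y\})-h(\{0,e_1\})|^2\lesssim\log(2+|y|)\,\bar{\mathcal D}(h)$. The same holds for any function of $y\in\mathbb Z^2\setminus\{0\}$, with its nearest-neighbour energy.*
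2. *If $m\ge3$ and $h\in\ell^2$, then $\sum_Ah(A)^2/\operatorname{diam}(A)^2\lesssim_m\bar{\mathcal D}(h)$.*
3. *If $\bar{\mathcal D}(h)<\infty$, there are finitely supported $h_s$ with $\bar{\mathcal D}(h-h_s)\to0$.*

*Proof.* View $h(\{0,y_1,\dots,y_{m-1}\})$ as a function on $\mathbb Z^{2m-2}$, and extend it to the diagonals by copying its value at a nearest point. Two $m$-sets at bounded distance are joined by boundedly many transpositions. So the extension has lattice energy $\asymp_m\bar{\mathcal D}(h)$.

Item 1 is now the logarithmic resistance bound in $\mathbb Z^2$, and item 2 is the lattice Hardy inequality. For item 3, subtract the mean over the annulus $s\le|y|\le2s$, cut off across this annulus, and symmetrise. By Poincaré's inequality, the error is controlled by the energy outside a ball of radius of order $s$. ∎

**Lemma 2.2.** *Let $g$ be homogeneous of degree $n$, and set $\varrho_g(B)=\sum_x\sum_{A\supset x+B}g(A)^2$. For fixed $B$ with $|B|\ge2$, and for $s\ge2$,*
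$$\varrho_g(B)\lesssim_Bn\log s\ \mathcal D(g)+n^2s^{-2}\|g\|^2.\tag{2.5}$$
*The last term can be omitted if $g$ vanishes on sets of diameter at least $s$. If $n\ge3$, then*
$$\sum_{B\in\mathcal X_3}\frac{\varrho_g(B)}{\operatorname{diam}(B)^2}\lesssim n^2\mathcal D(g),\qquad n\sum_A\frac{g(A)^2}{\operatorname{diam}(A)^2}\lesssim\mathcal D(g).\tag{2.6}$$
*The same bounds hold per unit volume, that is, for finitely supported $g$ on $\mathcal X_n$, with $\bar{\mathcal D}$ in place of $\mathcal D$.*

*Proof.* Consider $\varrho_g$ on $\mathcal X_m$, where its sum is $\binom nm\|g\|^2$. The triangle inequality in $\ell^2$ gives
$$\big(\sqrt{\varrho_g(B^b)}-\sqrt{\varrho_g(B)}\big)^2\le\sum_x\sum_{A\supset x+B}\big(g(A^{x+b})-g(A)\big)^2.$$
When $A^b\ne A$, exactly $\binom{n-1}{m-1}$ of the $m$-subsets of $A$ are moved by $b$. Hence $\bar{\mathcal D}(\sqrt{\varrho_g})\le\binom{n-1}{m-1}\mathcal D(g)$.

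Since $\varrho_g$ decreases with $B$, it suffices to prove (2.5) for pairs. Apply Lemma 2.1(1) and average over $s\le|y|\le2s$. The first bound in (2.6) is Lemma 2.1(2) with $m=3$. The second follows because each $A$ has $\binom n3$ triples, all of diameter at most $\operatorname{diam}A$. For the last assertion, restrict $g$ to subsets of a large box and divide by its volume. ∎

### 2.3 The Itô trick

Let $\|w\|_{-1,T}=\sup\{\langle g,w\rangle:\mathcal D(g)+T^{-1}\|g\|^2\le1\}$. We use two classical facts. Bonami's inequality states that $\|f\|_{L^4}\lesssim_n\|f\|$ for $f$ of degree at most $n$. The Burkholder–Rosenthal inequality states that
$$\mathbf E\sup|M|^p\lesssim\mathbf E\langle M\rangle^{p/2}+\mathbf E\sum|\Delta M|^p\qquad(p\ge2).$$

**Lemma 2.3.** *Let $w_s$ be a continuous path of functions of degree at most $n$, and let $p\in\{2,4\}$. Then*
$$\Big\|\sup_{t\le T}\Big|\int_0^tw_s(\eta(s))\,ds\Big|\,\Big\|_{L^p}\le C\sqrt T\sup_s\|w_s\|_{-1,T}.$$
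*The constant $C$ depends on $n$ only when $p=4$.*

*Proof.* Let $S_Z$ generate the symmetric simple exclusion process with jumps in $Z$. It preserves degrees, and its Dirichlet form is comparable to $\mathcal D$. Put $h_s=(T^{-1}-S_Z)^{-1}w_s$. Then $\mathcal D(h_s)+T^{-1}\|h_s\|^2\lesssim\|w_s\|_{-1,T}^2$. The integral of $T^{-1}h_s$ is bounded by the Minkowski and Bonami inequalities.

To a jump from $x$ to $x+z$ at time $s$, with $z\in Z$, attach the weight $\nabla_{x,x+z}h_s/\theta_x(c_z+c^*_z)$, evaluated before the jump. Reversing the jump changes the sign of this weight, and the time-reversed process has rates $c^*$. Compensate the sum of the weights forwards and backwards in time, and add the two identities. This writes $\int S_Zh_s\,ds$ as a sum of a forward and a backward martingale increment.

For both martingales, the $p$-th moment is at most a constant times
$$\sup_s\Big[\Big(T\sum\|\nabla h_s\|_{L^p}^2\Big)^{p/2}+T\sum\|\nabla h_s\|_{L^p}^p\Big]\lesssim\sup_s\Big[(T\mathcal D(h_s))^{p/2}+T\mathcal D(h_s)\|h_s\|^{p-2}\Big],$$
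where the sums run over the bonds $\{x,x+z\}$ with $z\in Z$. This gives the claim. ∎

## 3 The microscopic fluctuation-dissipation relation

Let $\mathcal C$ be the space of local functions with no component of degree $0$ or $1$. For local $f$, let $\bar f(A)=\sum_xf(A+x)$, a finitely supported function on $\mathcal X$. Write $f\simeq g$ if $\bar f=\bar g$, and set
$$\langle\!\langle f,g\rangle\!\rangle=\sum_{A\in\mathcal X}\bar f(A)\bar g(A).$$
For $f\in\mathcal C$, the function $\overline{Lf}$ depends only on $\bar f$, and we identify $f$ with $\bar f$. By (2.1), $-\langle\!\langle f,Lf\rangle\!\rangle\asymp\bar{\mathcal D}(f)$.

Let $\mathcal H$ be the completion of $\mathcal C$ for $\bar{\mathcal D}^{1/2}$, and let $\|\cdot\|_*$ be the dual norm. By Lemma 2.1, elements of $\mathcal H$ are functions on $\mathcal X$, defined up to a constant on $\mathcal X_2$. They satisfy the second bound in (2.6) in each degree $n\ge3$. Also, $\|q\|_*<\infty$ for every local $q$ with $[q]_2=0$.

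**Proposition 3.1.** *If $w\in\mathcal C$ and $[w]_2=0$, then $\inf_{\psi\in\mathcal C}\|w+L\psi\|_*=0$.*

We will use this in the following form. Let $Q=\sigma_0\sigma_{e_1}$. Let $B_m$ be the average of $\sigma_B$ over the $m$-subsets $B$ of $\{1,\dots,R_0\}^2$.

**Proposition 3.2.** *For every $\varepsilon>0$ there are $R_0\ge1/\varepsilon$ and $\mathbb R^2$-valued functions $\psi,\xi_1,\xi_2$ with components in $\mathcal C$, such that $\|\xi_i\|\le\varepsilon$ and*
$$(W+L\psi)_{\ge2}\simeq\beta\mathfrak e\,Q+\sum_{m\ge3}[W]_mB_m+\sum_{i=1,2}\nabla_{0,e_i}\xi_i.\tag{3.1}$$
*Define a symmetric matrix $D^\psi$ by*
$$a^TD^\psi a=a^TD_0a-2\langle\!\langle a\cdot W^*,a\cdot\psi\rangle\!\rangle.$$
*If $a\neq0$ and $a\cdot j''(\rho)=0$, then $a^TD^\psi a$ has a finite positive limit as $\varepsilon\to0$.*

If $\beta>0$, we define $D_\perp=\lim\mathfrak f^TD^\psi\mathfrak f$, and then $D^{\lim}$ by (1.1). If $\beta=0$, we define $D^{\lim}=\lim D^\psi$.

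### 3.1 A sector bound

Call $\operatorname{sz}(A)=\max(|A|,\log_2\operatorname{diam}A)$ the size of $A$.

**Lemma 3.3.** *If $f,g\in\mathcal C$ are supported on sets of size at most $m$, then*
$$|\langle\!\langle g,Lf\rangle\!\rangle|\lesssim m\,\bar{\mathcal D}(f)^{1/2}\bar{\mathcal D}(g)^{1/2}.$$

*Proof.* By (2.2), we may take $f,g$ homogeneous of degrees $n,n'$. Replacing $L$ by $L^*$ if necessary, we may assume $n'\ge n$. With $\lambda(A,B)=\langle\sigma_A,L_0\sigma_B\rangle$,
$$\langle\!\langle g,Lf\rangle\!\rangle=\sum_{A,B\subset\Lambda}\lambda(A,B)\sum_{K\cap\Lambda=\emptyset}g(K\cup A)f(K\cup B).$$
The operator $L_0$ annihilates symmetric functions of the variables in $\Lambda$. So $\sum_{|B|=i}\lambda(A,B)=0$ for all $A$ and $i$. The right side is therefore a fixed linear combination of terms
$$\sum_{K\cap\Lambda=\emptyset}g(K\cup A)\big(f(K\cup B^b)-f(K\cup B)\big),\qquad b\subset\Lambda,\quad|A|\ge|B|\ge1.$$
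If $|A|\ge2$, the Cauchy–Schwarz inequality and (2.5) give the desired bound.

Otherwise $n=n'$ and $|A|=|B|=1$. We can replace $A$ by $B$ in the argument of $g$, at a cost $O(\bar{\mathcal D}(f)^{1/2}\bar{\mathcal D}(g)^{1/2})$. By (2.5), we can then add the sets $K$ that meet $\Lambda$ but avoid $b$. What remains, for a unit lattice vector $e$, is
$$\mathcal J=\sum_{B\in\mathcal X_n}\ \sum_{x\in B,\ x+e\notin B}g(B)\big(f(B^{x,x+e})-f(B)\big).$$

Order the points $x_1,\dots,x_n$ of a set $A$ line by line, the lines being parallel to $e$, and by decreasing $x\cdot e$ within each line. Let $A^{(i)}$ be obtained by shifting the first $i$ points by $e$. The map $(A,i)\mapsto(A^{(i-1)},x_i)$ is a bijection onto the pairs $(B,x)$ in the sum above. Its inverse shifts back the points that precede $x$. Since $f(A^{(n)})=f(A+e)=f(A)$,
$$\mathcal J=\sum_{A\in\mathcal X_n}\sum_{i=1}^n\big(g(A^{(i-1)})-g(A)\big)\big(f(A^{(i)})-f(A^{(i-1)})\big).$$
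Telescoping the first factor and applying the Cauchy–Schwarz inequality gives $|\mathcal J|\le n\,\bar{\mathcal D}(f)^{1/2}\bar{\mathcal D}(g)^{1/2}$. ∎

### 3.2 The Liouville theorem

*Proof of Proposition 3.1.* By duality, it suffices to show that $u=0$ whenever $u\in\mathcal H$ satisfies $\langle\!\langle u,Lf\rangle\!\rangle=0$ for all $f\in\mathcal C$.

For large $m$, let $U_m=\{A\in\mathcal X:|\operatorname{sz}(A)-m|\le r_0+5\}$, and define
$$E_m=\sum_{A\in U_m}\Big[\sum_b\big(u(A^b)-u(A)\big)^2+\mathbf 1_{|A|\ge3}\frac{|A|\,u(A)^2}{\operatorname{diam}(A)^2}\Big].$$
By (2.6), $\sum_mE_m<\infty$. Hence $\liminf mE_m=0$.

Normalise $u$ on $\mathcal X_2$ to have mean zero on the annulus $U_m\cap\mathcal X_2$. This does not change $\langle\!\langle u,Lf\rangle\!\rangle$, because $[Lf]_2=0$. Let $\zeta:\mathbb R_+\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
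$$\alpha_{n,s}(A)=\mathbf 1_{|A|\le n}\,\zeta(2^{-s}\operatorname{diam}A),\qquad f=\alpha_{m,m}u,\qquad h=u-f,$$
and let $\alpha=\alpha_{m+r_0,m+2}\,(1-\alpha_{m-r_0,m-2})$.

By (2.2), $\alpha=1$ on both sets of every pair $(A',A)$ that contributes to $\langle\!\langle h,Lf\rangle\!\rangle$. So Lemma 3.3 gives
$$\bar{\mathcal D}(f)\lesssim-\langle\!\langle f,Lf\rangle\!\rangle=\langle\!\langle h,Lf\rangle\!\rangle=\langle\!\langle\alpha h,L(\alpha f)\rangle\!\rangle\lesssim m\,\bar{\mathcal D}(\alpha h)^{1/2}\bar{\mathcal D}(\alpha f)^{1/2}.$$

The support of $\alpha$ and its neighbours lie in $U_m$. A transposition changes the cutoffs by $O(2^{-m})$, and at most $4|A|$ transpositions move $A$. In degrees at least three, differentiating the cutoffs therefore produces the second term of $E_m$. In degree two, it produces a term bounded by the first term of $E_m$, by Poincaré's inequality on the annulus. Thus $\bar{\mathcal D}(\alpha h)+\bar{\mathcal D}(\alpha f)\lesssim E_m$, and $\bar{\mathcal D}(f)\lesssim mE_m$.

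Since $f=u$ on sets of size at most $m$, letting $m\to\infty$ along a suitable subsequence gives $\bar{\mathcal D}(u)=0$. ∎

### 3.3 The renormalised diffusivity

*Proof of Proposition 3.2.* Let $w=W_{\ge2}-\beta\mathfrak eQ$. By Proposition 3.1, choose $\psi$ with $\|w+L\psi\|_*\le\varepsilon/10$. Lemma 2.1(2) gives $\|B_m\|_*\lesssim_mR_0^{-1}$ for $m\ge3$. So for $R_0$ large,
$$q=(w+L\psi)_{\ge2}-\sum_{m\ge3}[W]_mB_m$$
satisfies $\|q\|_*\le\varepsilon/5$ and $[q]_n=0$ for every $n$. We treat its two components separately.

Regard $\mathcal X$ as a graph, with an edge from $A$ to $A^{0,e_i}$ for each $i$ and each set $A$ with $0\in A$, $e_i\notin A$. A finitely supported flow $(\xi_i(A))$ defines functions $\xi_i=\sum_A\xi_i(A)\sigma_A$, and its divergence is $\overline{\sum_i\nabla_{0,e_i}\xi_i}$. Each $\mathcal X_n$ is connected, so some such flow has divergence $\bar q$.

The orthogonal complement of the finite cycles consists of the square-summable gradients. Hence the infimum of the norms of these flows is the supremum of $\langle\!\langle q,u\rangle\!\rangle$ over all $u$ with $\bar{\mathcal D}(u)\le2$. By Lemma 2.1(3), this equals $\sqrt2\|q\|_*$. This proves (3.1).

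For two choices $\psi,\psi'$, coercivity gives $\bar{\mathcal D}(\psi-\psi')^{1/2}\lesssim\|L(\psi-\psi')\|_*$. So $\psi$ converges in $\mathcal H$ as $\varepsilon\to0$. If $a\cdot j''(\rho)=0$, then $\|a\cdot W^*\|_*<\infty$, and $a^TD^\psi a$ converges.

To prove positivity, let $\psi_a=a\cdot\psi$ and
$$\mathcal E=\tfrac12\sum_zE\Big[c_z\Big(\kappa^{-1}a\cdot z+\sum_x\nabla_{0,z}\theta_x\psi_a\Big)^2\Big].$$
This is the Dirichlet form per site of the formal function $\sum_x\big((a\cdot x)\sigma_x+\theta_x\psi_a\big)$. By (2.1) and orthogonality of degrees, $\mathcal E\gtrsim|a|^2$. Expanding the square and using $c_z(\eta^{0,z})=\theta_zc^*_{-z}(\eta)$ gives
$$\mathcal E=\tfrac12a^TD^\psi a-\langle\!\langle a\cdot W+L\psi_a,\psi_a\rangle\!\rangle.\tag{3.2}$$
The last term tends to zero. ∎

## 4 Comparison between the exclusion and SBE generators

From now on $\tau$ is large, and
$$\ell=\log\tau,\qquad R=\exp(\ell^{1/20}).$$

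Consider sequences $F=(F_n)$ of symmetric functions on $(\mathbb R^2)^n$, with norm $\|F\|^2=\sum_n\frac1{n!}\int|F_n|^2$. Let $N$ multiply $F_n$ by $n$. Let $\|\nabla F\|$ and $\|\partial_{\mathfrak e}F\|$ be the norms of $|k|\hat F$ and $|\mathfrak e\cdot k|\hat F$. Set
$$IF=\sum_AF_{|A|}(A)\sigma_A,\qquad\mathsf a_xF=F(x,\cdot).$$
We call $F$ *slow* if its degree is $O(\ell)$ and $\hat F$ is supported in $|k|_\infty=O(1/R)$.

Define a commutative product by $\sigma_A\circ\sigma_B=\mathbf 1_{A\cap B=\emptyset}\,\sigma_{A\cup B}$. For a vector-valued local function $q$, put
$$q\diamond\nabla F=\sum_x\sum_{i=1,2}\theta_xq_i\circ I(\partial_{x^i}\mathsf a_xF).$$
For scalar $q$, define $q\diamond\partial_{\mathfrak e}F$ similarly. With $\psi$ from Proposition 3.2, the *corrected* function is
$$\tilde F=IF+\psi\diamond\nabla F.$$

Errors are measured in the norm $\|\cdot\|_-$ dual to $\|g\|_+^2=\mathcal D(g)+\tau^{-1}\|g_{\ge2}\|^2$. For sequences $H$, we let $\|H\|_-$ be the norm of $(|k|^2+\tau^{-1}\mathbf 1_{n\ge2})^{-1/2}\hat H$.

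Let $\mathcal V$ and $\mathcal B^\psi$ be the Fourier multipliers $\mathrm i\sum_iv\cdot k_i$ and $-\frac12\sum_ik_i^TD^\psi k_i$. Define
$$\widehat{\mathcal A_-F}(k)=\frac{\beta}{2\pi}\sum_i\mathrm i(\mathfrak e\cdot k_i)\int\hat F\big(\tfrac{k_i}2+p,\tfrac{k_i}2-p,k_{\setminus i}\big)\,dp,$$
$$\widehat{\mathcal A_+F}(k')=\frac\beta\pi\sum_{i<j}\mathrm i(\mathfrak e\cdot k_1)\,\mathbf 1_{\underline p(k)<|p|\le1/R}\,\hat F(k).\tag{4.1}$$
In (4.1), $k=(k_i'+k_j',k'_{\setminus i,j})$, $p=(k'_i-k'_j)/2$, and $\underline p(k)=R\max(|k|_\infty,\tau^{-1/2})$. These are the annihilation operator and a truncated creation operator of the SBE.

**Theorem 4.1.** *For slow $F$ with $F_0=0$,*
$$\big\|L\tilde F-\widetilde{\mathcal VF}-I(\mathcal B^\psi+\mathcal A_++\mathcal A_-)F\big\|_-\lesssim\varepsilon\|N\nabla F\|+\beta\sqrt{\log R}\,\|N\partial_{\mathfrak e}F\|+C_\varepsilon\frac{\ell^{C_\varepsilon}}R\|\nabla F\|.$$

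An error bounded by the last term will be called *negligible*.

### 4.1 Estimates for slow functions

Let $h$ be a Hilbert-valued function on $\mathbb R^2$ with frequencies $O(1/R)$. The sampling theorem and Bernstein's inequality give, for all $y$,
$$\sum_{x\in\mathbb Z^2}\|h(x+y)\|^2=\int\|h\|^2,\qquad\sup\|h\|^2+\int\|\nabla h\|^2\lesssim R^{-2}\int\|h\|^2.\tag{4.2}$$
We apply these one variable at a time. Thus $\|IF\|\le\|F\|$. Up to powers of $\ell$, each further derivative costs a factor $R^{-1}$. So does each variable that is fixed at a prescribed position relative to another.

**Lemma 4.2.**

1. *If $q\in\mathcal C$ and the $H_x\in L^2(\nu_\rho)$ have degree $O(\ell)$, then*
$$\Big\|\sum_x\theta_xq\circ H_x\Big\|_-\lesssim_q\ell\Big(\sum_x\|H_x\|^2\Big)^{1/2}.$$
*The same bound holds in $L^2$ for any local $q$ of mean zero.*
2. *If $\xi$ is local and the $G_x$ are slow, then*
$$\Big\|\sum_x\theta_x(\nabla_b\xi)\circ IG_x\Big\|_-\le\big(\|\xi\|+C_{\xi,b}\,\ell^2/R\big)\Big(\sum_x\|G_x\|^2\Big)^{1/2}.$$
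3. *If $H$ is slow and $H_0=0$, then $\|IH\|_-\lesssim\|H\|_-$.*

*Proof.* For item 1, note that $|\langle g,\sum_x\sigma_{x+B}\circ H_x\rangle|^2\le\varrho_g(B)\sum_x\|H_x\|^2$, and that only degrees $O(\ell)$ of $g$ matter. Apply (2.5) with $s=\sqrt\tau$. For the $L^2$ bound, use $\varrho_g(B)\lesssim\ell\|g\|^2$ when $B\ne\emptyset$.

For item 2, take a box $\Lambda'$ containing $b$ and the support of $\xi$. Let $H'_x$ collect the monomials of $IG_x$ that avoid $x+\Lambda'$. Then $\theta_x(\nabla_b\xi)\circ H'_x=\nabla_{x+b}(\theta_x\xi\cdot H_x')$. Its pairing with $g$ is at most $\|\nabla_{x+b}g\|\,\|\xi\|\,\|G_x\|$, which gives the main term.

By (4.2), the other monomials have total norm $O(\sqrt\ell R^{-1}\|G_x\|)$. Their product with $\theta_x\nabla_b\xi$ contains at least two points of $x+\Lambda'$, so item 1 applies.

For item 3, write $H=\tau^{-1}U_{\ge2}-\Delta U$, where $\Delta$ is the lattice Laplacian in all variables. Then $\tau^{-1}\|U_{\ge2}\|^2+\|\nabla U\|^2\asymp\|H\|_-^2$. Summation by parts gives
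$$-I\Delta U=\sum_{x,i}(\sigma_{x+e_i}-\sigma_x)\circ I(\mathsf a_{x+e_i}U-\mathsf a_xU).$$
Apply item 2 with $\xi=\sigma_0$. ∎

### 4.2 Proof of Theorem 4.1

For finitely supported $\phi$, let $E_\phi=\prod_x(1+\phi(x)\sigma_x)=I\big((\phi^{\otimes n})_n\big)$. Note that $E_\phi\circ E_{-\phi}=1$.

Suppose that an operator $P$ acts only on the variables in a finite set. Then $PE_\phi=\mathcal P(\phi)\circ E_\phi$, where $\mathcal P(\phi)=E_{-\phi}\circ PE_\phi$. This is a polynomial in the values of $\phi$ on that set, and its coefficients are functions of the same variables.

By polarisation and continuity, an identity of this form holds for $IF$ in place of $E_\phi$, with each factor $\phi(y)$ replaced by $\mathsf a_y$ acting on $F$. Taking $P=L_x$ and summing over $x$ gives
$$LIF=\sum_{A}\sigma_A\circ I\big(\mathcal G_A(\mathsf a)F\big).\tag{4.3}$$
Here $\mathcal G_\emptyset(\phi)=E[LE_\phi]=0$. For $A\neq\emptyset$, the polynomial $\mathcal G_A$ is translation covariant, depends only on $\phi$ near $A$, and vanishes unless $A$ has bounded diameter. It also vanishes on constant $\phi$, since $L_xE_\phi=0$ when $\phi$ is constant on $x+\Lambda$.

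*Step 1. The terms with $|A|\ge2$.* The homogeneous part of degree $m$ of $\mathcal G_A$ vanishes on constants. It therefore produces differences $F(y_1,\dots,y_m,\cdot)-F(y_1',\dots,y_m',\cdot)$, with all $y_i,y_i'$ near $A$. By Taylor's formula and (4.2), their $\ell^2$-norm over the translates of $A$ is $O(\ell^CR^{1-m}\|\nabla F\|)$. Applied to all $A\neq\emptyset$, this and Lemma 4.2(1) give
$$\|LIF\|\lesssim\ell^C\|\nabla F\|.\tag{4.4}$$

For $|A|\ge2$, Lemma 4.2(1) shows that the terms with $m\ge2$ are negligible. The terms with $m=1$ are given by (2.3). By Taylor's formula, they equal $W_{\ge2}\diamond\nabla F$ up to a negligible error.

*Step 2. The terms with $|A|=1$.* We have $\mathcal G_{\{x\}}(\phi)=\langle L^*\sigma_x,E_\phi\rangle$ and $L^*\sigma_x=\kappa^{-1}\sum_z(\theta_{x-z}-\theta_x)c_z^*$. So these terms sum to $IH$, where
$$H(x_1,\dots,x_n)=\kappa^{-1}\sum_{z,B}c_z^*(B)\sum_i\big[F(x_i-z+B,x_{\setminus i})-F(x_i+B,x_{\setminus i})\big].$$
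We estimate $H$ using Lemma 4.2(3). By (2.4), the terms with $|B|=1$ give $\mathcal VF+\mathcal B^0F$ up to a negligible error, where $\mathcal B^0$ corresponds to $D_0$.

For $|B|\ge2$, the $i$-th summand carries the Fourier factor $e^{-\mathrm ik_i\cdot z}-1$. Its norm $\|\cdot\|_-$ is therefore at most a constant times $\ell^C(\int\|F(x+B,\cdot)\|^2dx)^{1/2}$. If $|B|\ge3$, this is negligible. Indeed, apply the Cauchy–Schwarz inequality in Fourier variables together with
$$\int_{|p|,|q|\lesssim1/R}\frac{dp\,dq}{|p|^2+|q|^2}\lesssim R^{-2}.$$

If $|B|=2$, then (4.2) lets us replace $F(x+B,\cdot)$ by $F(x,x,\cdot)$, and the Fourier factor by $-\mathrm ik_i\cdot z$, with negligible errors. Since $[W^*]_2=-\beta\mathfrak e$, the result is
$$\beta\sum_i\mathfrak e\cdot\nabla_{x_i}\big[F(x_i,x_i,x_{\setminus i})\big]=\mathcal A_-F.$$

*Step 3. The corrector.* Treat each component of $\psi$ separately, and write $L(\psi\circ f)=\psi\circ Lf+Pf$. The first part contributes $\sum_x\theta_x\psi\circ LI(\nabla_x\mathsf a_xF)$. This is negligible by Lemma 4.2(1), (4.4) and (4.2). By the same lemma, $\psi\diamond\nabla\mathcal VF$ is negligible.

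The operator $P$ acts on finitely many variables, because distant $L_y$ commute with $\psi\circ{}$. Its polynomial satisfies $\mathcal P(0)=L\psi$. Moreover $\mathcal P(\phi)_0=0$ and $[\mathcal P(\phi)]_1=0$. Indeed, $L(\psi\circ E_\phi)$ has these two properties, and $\psi\circ LE_\phi$ has no component of degree below two.

Each coefficient of $\mathcal P$ is thus an element of $\mathcal C$ plus a finite sum of terms $\nabla_b\xi$. A nonconstant monomial of $\mathcal P$ fixes a further variable of $\nabla F$ near $x$. By (4.2) and Lemma 4.2(1)–(2), its contribution is negligible. We are left with $(L\psi)\diamond\nabla F$.

The part $(L\psi)_1\diamond\nabla F$ is $I$ applied to a Fourier multiplier of $F$. By (2.3) for $L^*$,
$$\sum_y(a\cdot y)\langle\sigma_y,L(a\cdot\psi)\rangle=\langle\!\langle a\cdot W^*,a\cdot\psi\rangle\!\rangle.$$
Since also $[L\psi]_1=0$, this multiplier is $\mathcal B^\psi-\mathcal B^0$ up to a negligible cubic remainder.

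*Step 4. The fluctuation-dissipation relation.* It remains to treat $(W+L\psi)_{\ge2}\diamond\nabla F$. Translating a monomial of $W+L\psi$ changes this by a negligible amount, by Lemma 4.2(1) and (4.2). We may therefore substitute (3.1).

By Lemma 4.2(2), the terms containing $\xi_i$ contribute $O(\varepsilon\|\nabla F\|)$ plus a negligible error. For $m\ge3$ and $g$ of degree $n$, the average of $\varrho_g(B)$ over the sets defining $B_m$ is at most its average over triples in the same box. By (2.6), this is $O(R_0^{-2}n^2\mathcal D(g))$. So the terms containing $B_m$ contribute $O(\varepsilon\|N\nabla F\|)$.

*Step 5. The quadratic term.* Finally we compare $\beta Q\diamond\partial_{\mathfrak e}F$ with $I\mathcal A_+F$. By orthogonality, take $F$ of degree $n$ and $g$ of degree $n+1$. Put $G_x=\mathfrak e\cdot\nabla_x\mathsf a_xF$, and for $y\neq0$ let
$$u(y)=\sum_x\langle g,\sigma_x\sigma_{x+y}\circ IG_x\rangle.$$

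Let $\{y,y'\}$ be a bond avoiding $0$. In $u(y')-u(y)$, the monomials of $IG_x$ that avoid $x+y$ and $x+y'$ multiply a gradient of $g$. Each such gradient occurs for at most $n+1$ choices of $x$. The other monomials fix one variable of $G_x$, and multiply values of $g$ on sets containing the whole bond $x+\{y,y'\}$. Hence (4.2) and (2.5) give
$$\sum_{\{y,y'\}}|u(y')-u(y)|^2\lesssim(n+\ell^CR^{-2})\,\|g\|_+^2\,\|\partial_{\mathfrak e}F\|^2.$$

Let $\chi$ be a real even Schwartz function such that $m(p)=\int\chi(y)e^{-\mathrm ip\cdot y}dy$ equals $1$ for $|p|\le2$ and $0$ for $|p|\ge3$. Set $\chi_R=R^{-2}\chi(\cdot/R)$, so that $\sum_y\chi_R(y)=1$. By Lemma 2.1(1), and by Lemma 4.2(1) for the omitted point $y=0$,
$$\Big|u(e_1)-\sum_{y\ne0}\chi_R(y)u(y)\Big|\lesssim\sqrt{n\log R}\,\|g\|_+\|\partial_{\mathfrak e}F\|.$$

We have $\beta\sum_{y\neq0}\chi_R(y)u(y)=\langle g,IH\rangle$, where $H$ is given by (4.1) with the indicator replaced by $\frac12(m(Rk_i')+m(Rk_j'))$. This multiplier and the indicator differ only where $|p|\le\underline p(k)$ or $1/R\le|p|\le C/R$. On that region,
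$$\int\frac{dp}{|p|^2+|k|_\infty^2+\tau^{-1}}\lesssim\log R.$$
The Cauchy–Schwarz inequality in the sum over $i<j$ now gives $\|H-\mathcal A_+F\|_-\lesssim\beta n\sqrt{\log R}\,\|\partial_{\mathfrak e}F\|$. Lemma 4.2(3) completes the proof. ∎

## 5 From the SBE Ansatz to the macroscopic fluctuation-dissipation relation

Fix $n_0\ge1$. Call $\varphi$ *admissible* if it is real, homogeneous of degree $n_0$, and $\hat\varphi$ is supported in $|k|_\infty\le\ell^{1/10}$. Define
$$U_t\varphi(x_1,\dots,x_{n_0})=(\det\Sigma_\tau)^{-n_0/2}\,\varphi\big(\Sigma_\tau^{-1}(x_1-\tau tv),\dots,\Sigma_\tau^{-1}(x_{n_0}-\tau tv)\big).$$
Let $\mathcal L^{\lim}$ be the multiplier $-\frac12\sum_ik_i^TD^{\lim}k_i$.

**Proposition 5.1.** *There are $\varepsilon_\tau\to0$ and linear maps $J_t$, $C^1$ in $t$ and with values of bounded degree for each $\tau$, with the following properties. For all admissible $\varphi$ and all $t$, the function $J_t\varphi-IU_t\varphi$ has no component of degree below two, and*
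$$\|J_t\varphi-IU_t\varphi\|\le\ell^{-2}\|\nabla\varphi\|,\tag{5.1}$$
$$\big\|(\partial_t+\tau L)J_t\varphi-IU_t\mathcal L^{\lim}\varphi\big\|_-\le\varepsilon_\tau\sqrt\tau\,\big(\|\nabla\varphi\|+\mathbf 1_{n_0\ge2}\|\varphi\|\big).\tag{5.2}$$

*Proof.* We fix $\varepsilon$ and prove the statement for large $\tau$, with $\varepsilon_\tau$ replaced by a quantity that vanishes as $\tau\to\infty$ and then $\varepsilon\to0$. A diagonal argument then concludes.

Let $\Phi=U_t\varphi$, so that $\partial_t\Phi=-\tau\mathcal V\Phi$. If $\beta=0$, take $J_t\varphi=\tilde\Phi$ and apply Theorem 4.1 and Lemma 4.2. Assume now $\beta>0$.

*Step 1. The Ansatz.* Define
$$\Upsilon(s)=\Big(1+\frac{3\beta^2}{\pi\sqrt{D_\perp}}\log_+\frac1{Rs}\Big)^{2/3},\qquad\mu(p)=\Upsilon(|p|)(\mathfrak e\cdot p)^2+D_\perp(\mathfrak f\cdot p)^2,$$
and write $\Upsilon_k=\Upsilon(\underline p(k))$. We use the identity
$$\int_0^{2\pi}\frac{d\vartheta}{x\cos^2\vartheta+D_\perp\sin^2\vartheta}=\frac{2\pi}{\sqrt{xD_\perp}}$$
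and its derivative in $x$. In polar coordinates they give, for $\gamma>0$,
$$\frac{\beta^2}{\pi^2}\int_{s<|p|\le1/R}\frac{dp}{\mu(p)}=\Upsilon(s)-1,\qquad\frac{\beta^2}{\pi^2}\int_{s<|p|\le1/R}\frac{\Upsilon(|p|)^\gamma(\mathfrak e\cdot p)^2}{\mu(p)^2}\,dp=\frac{\Upsilon(s)^\gamma-1}{2\gamma}.\tag{5.3}$$

Let $\mathcal T$ be defined by (4.1) with an additional factor $1/\mu(p)$. Set
$$F^j=\mathcal T^j\Phi,\qquad F=\sum_{j\ge0}F^j,\qquad J_t\varphi=\tilde F.$$
On the support of $\widehat{F^j}$, for $j\ge1$, we have $R^j\tau^{-1/2}\le|k|_\infty\le2/R$. So the sum has at most $\ell$ terms and $F$ is slow. Since $\mathcal T$ commutes with translations, $\partial_tF=-\tau\mathcal VF$.

*Step 2. Energy estimates.* In a nonzero summand of (4.1), $k'_i$ and $k_j'$ are the two largest frequencies. So different summands have disjoint supports. Write $k'=(k_1/2+p,k_1/2-p,k_2,\dots,k_n)$. For $H$ of degree $n$ and any symmetric weight $\mathcal M\ge0$, we obtain
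$$\|\mathcal M^{1/2}\widehat{\mathcal TH}\|^2=\frac1{(n-1)!}\int|\hat H(k)|^2\,\frac{(\mathfrak e\cdot k_1)^2}2\,\frac{\beta^2}{\pi^2}\int_{\underline p(k)<|p|\le1/R}\frac{\mathcal M(k')}{\mu(p)^2}\,dp\,dk.\tag{5.4}$$
On this domain $|k|_\infty\le|p|/R$ and $|p|\le|k'|_\infty\le2|p|$. Hence, for unit vectors $a$,
$$0\le\Upsilon(|p|)-\Upsilon_{k'}\lesssim\log R,\qquad0\le|a\cdot k'|^2-2(a\cdot p)^2\lesssim\ell R^{-2}|p|^2.\tag{5.5}$$

Let $\mathsf E_\gamma(H)=\|\Upsilon_k^{\gamma/2}|\mathfrak e\cdot k|\hat H\|^2$. For $\gamma\in\{3/4,1\}$, the relations (5.3)–(5.5) give
$$\mathsf E_\gamma(\mathcal TH)\le\Big(\frac1{2\gamma}+O(\ell^3R^{-2})\Big)\mathsf E_\gamma(H)\le\frac34\mathsf E_\gamma(H).$$
Since $|k'|^2\lesssim\mu(p)$, they also give $\|\nabla\mathcal TH\|^2\lesssim\mathsf E_1(H)$.

By scaling, $\tau\|\nabla\Phi\|^2\le\|\nabla\varphi\|^2$ and $\tau\mathsf E_\gamma(\Phi)\lesssim\ell^{2(\gamma-1)/3}\|\nabla\varphi\|^2$. Summing over $j$ yields
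$$\sqrt\tau\,\|N\nabla F\|\lesssim_{n_0}\|\nabla\varphi\|,\qquad\sqrt\tau\,\|N\partial_{\mathfrak e}F\|\lesssim_{n_0}\ell^{-1/12}\|\nabla\varphi\|.\tag{5.6}$$
The lower bound on the frequencies gives $\|F-\Phi\|\le R^{-1}\sqrt\tau\|\nabla F\|$. Together with Lemma 4.2(1), this proves (5.1).

*Step 3. The action of the generator.* Let $\mathcal B$ and $\Gamma$ be the multipliers
$$\mathcal B=-\tfrac12\big(|\mathfrak e\cdot k|^2+D_\perp|\mathfrak f\cdot k|^2\big),\qquad\Gamma=\tfrac12\big(\Upsilon_k|\mathfrak e\cdot k|^2+D_\perp|\mathfrak f\cdot k|^2\big).$$
First,
$$\|(\mathcal B^\psi-\mathcal B)F\|_-\lesssim|\mathfrak f^TD^\psi\mathfrak f-D_\perp|\,\|\nabla F\|+C_\varepsilon\|\partial_{\mathfrak e}F\|.\tag{5.7}$$
Next, $\mathcal A_+F^{j-1}$ equals $F^j$ multiplied by $\mu(p)$. So (5.5) gives, for $j\geq1$,
$$\|\mathcal A_+F^{j-1}-\Gamma F^j\|_-\lesssim\log R\,\|\partial_{\mathfrak e}F^j\|+\ell^CR^{-2}\|\nabla F^j\|.\tag{5.8}$$

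Split $\mathcal A_-F^{j+1}$ according to whether the contracted pair consists of the two largest frequencies. By (5.3), the part where it does is exactly $-\frac12(\Upsilon_k-1)|\mathfrak e\cdot k|^2F^j$.

In the other part, one of the two largest frequencies survives in the output $k$. One of the contracted frequencies is smaller than it by a factor of at least $R/2$. The integral in $\mathcal A_-$ thus runs over two discs of radius $2|k|_\infty/R$. The input frequency has norm at least $|k|_\infty/2$, so the Cauchy–Schwarz inequality gives
$$\|\mathcal BF^j+\mathcal A_-F^{j+1}+\Gamma F^j\|_-\lesssim\ell^CR^{-1}\|\nabla F^{j+1}\|.\tag{5.9}$$

We have $\mathcal A_-\Phi=0$ if $n_0=1$. Otherwise, each frequency of $\Phi$ lies in a set of area $O(\ell^{1/5}/\det\Sigma_\tau)$. The same inequality then gives $\tau\|\mathcal A_-\Phi\|_-^2\lesssim_{n_0}\ell^{-2/15}\|\varphi\|^2$.

Sum (5.8) and (5.9) over $j$. The terms $\Gamma F^j$ cancel for $j\ge1$. By (5.6), (5.7) and $\log R=o(\ell^{1/12})$, the function $\tau(\mathcal B^\psi+\mathcal A_++\mathcal A_-)F$ equals $-\tau\Gamma\Phi$ up to an error allowed in (5.2).

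On the support of $\hat\Phi$, we have $\Upsilon_k=d^{\lim}\ell^{2/3}+O(1)$. Hence
$$\|\tau\Gamma\Phi+U_t\mathcal L^{\lim}\varphi\|_-\lesssim\tau\|\partial_{\mathfrak e}\Phi\|\le\sqrt\tau\,\ell^{-1/3}\|\nabla\varphi\|.$$
Theorem 4.1, Lemma 4.2(3) and (5.6) now prove (5.2). ∎

## 6 The superdiffusive invariance principle

By Lemma 2.3, for every $T$,
$$\Big\|\sup_{t\le T}\Big|\int_0^tw_s(\eta(\tau s))\,ds\Big|\,\Big\|_{L^2}\lesssim_T\tau^{-1/2}\sup_s\|w_s\|_-.\tag{6.1}$$
We write $\mathcal F_t$ for the $\sigma$-field generated by the process up to time $\tau t$, and $K_t=e^{t\mathcal L^{\lim}}$.

### 6.1 Convergence of the finite-dimensional laws

Let $\varphi$ be homogeneous, with $\hat\varphi$ compactly supported. Apply Dynkin's formula to $J_rK_{t-r}\varphi$ for $r\in[s,t]$. The drift is the error in (5.2) for $K_{t-r}\varphi$, plus $(IU_r-J_r)\mathcal L^{\lim}K_{t-r}\varphi$. By (5.1), (5.2) and (6.1),
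$$\mathbf E\big[(IU_t\varphi)(\eta(\tau t))\,\big|\,\mathcal F_s\big]-(IU_sK_{t-s}\varphi)(\eta(\tau s))\to0\quad\text{in }L^2.\tag{6.2}$$

Let $\phi$ be a real Schwartz function with $\hat\phi$ compactly supported. Apply (6.2) to $\phi^{\otimes n}$, multiply by $\mathrm i^n$, and sum over $n$. The sum converges uniformly in $\tau$, because $\|IU_t\phi^{\otimes n}\|\le\|\phi\|^n/\sqrt{n!}$.

With $\Phi=U_t\phi$, we have $\sup|\Phi|\to0$ and $\sum_x\Phi(x)^2=\|\phi\|^2$. Expanding the logarithm,
$$\sum_n\mathrm i^nIU_t\phi^{\otimes n}=\prod_x\big(1+\mathrm i\Phi(x)\sigma_x\big)=\exp\Big(\mathrm i\sum_x\Phi(x)\sigma_x+\tfrac12\|\phi\|^2\Big)+o_{L^2}(1).$$
Here we used that $\sum_x\Phi(x)^2\sigma_x^2$ is bounded and tends to $\|\phi\|^2$ in $L^2$. Consequently,
$$\mathbf E\big[e^{\mathrm iY^\tau_t(\phi)}\,\big|\,\mathcal F_s\big]=\exp\Big(\mathrm iY_s^\tau(K_{t-s}\phi)-\tfrac12\big(\|\phi\|^2-\|K_{t-s}\phi\|^2\big)\Big)+o_{L^2}(1).$$

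The exponential on the right is the conditional characteristic function of the limiting equation. Iterating gives
$$\mathbf E_\eta\Big[e^{\mathrm i\sum_iY^\tau_{t_i}(\phi_i)}\Big]-\mathbf E^{\lim}_{Y_0^\tau(\eta)}\Big[e^{\mathrm i\sum_iY^{\lim}_{t_i}(\phi_i)}\Big]\to0\quad\text{in }L^2(\nu_\rho).\tag{6.3}$$
This extends to all Schwartz functions $\phi_i$ by density, since the variance of either field tested against $\phi$ tends to $\|\phi\|^2$. As $Y_0^\tau$ converges in law to white noise, the finite-dimensional laws converge.

### 6.2 Tightness

By Mitoma's criterion [Mit83], it suffices to prove that $Y^\tau(\varphi)$ is tight on $[0,T]$ for each Schwartz function $\varphi$.

*Step 1. Very short times.* There is a Schwartz seminorm $|\cdot|_{\mathcal S}$ such that, for $\tau^{-2}\le\delta\le1$ and all $s$,
$$\Big\|\sup_{s\le t\le s+\delta}|Y^\tau_t(\varphi)-Y^\tau_s(\varphi)|\Big\|_{L^4}\lesssim\sqrt{\delta\ell}\,|\varphi|_{\mathcal S}.\tag{6.4}$$
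To see this, write $(\partial_t+\tau L)IU_t\varphi=\tau w_t$. By (2.3), $w_t$ has bounded degree. By (2.4), its linear part has $L^2$-norm $O(\tau^{-1}|\varphi|_{\mathcal S})$. Using (2.5) for the rest gives $\|w_t\|_{-1,\tau}\lesssim\sqrt{\ell/\tau}\,|\varphi|_{\mathcal S}$. Lemma 2.3 with $p=4$ then bounds the drift.

The Dynkin martingale has predictable variation growing at rate $O(|\varphi|_{\mathcal S}^2)$, and jumps of size $O(\tau^{-1}|\varphi|_{\mathcal S})$. The Burkholder–Rosenthal inequality completes the proof of (6.4).

Taking $\delta=\ell^{-3}$ and summing fourth moments shows that the largest oscillation between consecutive points of the grid $\ell^{-3}\mathbb Z\cap[0,T]$ tends to zero in probability. It remains to control the process on this grid.

*Step 2. Reduction to a martingale.* Let $\varphi^\tau$ be a smooth Fourier truncation of $\varphi$ at frequency $\ell^{1/10}$. Then $|\varphi-\varphi^\tau|_{\mathcal S}=O(\ell^{-1})$. By (6.4), $\sup_{t\le T}|Y^\tau_t(\varphi-\varphi^\tau)|\to0$ in $L^2$.

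Let $M$ be the Dynkin martingale of $J_t\varphi^\tau$. By Proposition 5.1 and (6.1),
$$Y^\tau_t(\varphi)=Y^\tau_0(\varphi)+\int_0^tY^\tau_s(\mathcal L^{\lim}\varphi^\tau)\,ds+M_t+\mathcal R_t,\tag{6.5}$$
where $\mathcal R_t\to0$ in $L^2$ for each $t$. The maximum of $|\mathcal R_t|$ over the grid also tends to zero. Indeed, the grid has $O(\ell^3)$ points, and the boundary terms (5.1) have second moment $O(\ell^{-4})$. The integral in (6.5) has its derivative bounded in $L^2$, so it is tight in $C[0,T]$.

*Step 3. The martingale.* For $a,h>0$, Doob's inequality gives
$$\mathbf P\Big(\sup_{s\le h}|M_{t+s}-M_t|\ge4a\Big)\le a^{-1}\,\mathbf E\big(|M_{t+h}-M_t|-3a\big)_+.$$
By (6.5), Section 6.1 and boundedness in $L^2$, the upper limit of the right side is at most
$$a^{-1}\,\mathbf E\big(|Y^{\lim}_{t+h}(\varphi)-Y^{\lim}_t(\varphi)|-a\big)_++O_a(h^2)=O_a(h^2).$$
Sum over $\lceil T/h\rceil$ intervals and let $h\to0$. This controls the modulus of continuity of $M$. Hence $Y^\tau(\varphi)$ is tight, and its limit points are continuous.

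### 6.3 Proof of Theorem 1.2

The first assertion follows from Sections 6.1 and 6.2. For (1.2), let $G_\tau(\eta)$ be the sign of the difference inside the absolute value. Consider the law of $Y^\tau$ and the law of $Y^{\lim}$ started from $Y_0^\tau$, both weighted by $1+G_\tau(\eta(0))\in[0,2]$.

The first family is tight by Section 6.2. The second is tight because $Y_t^{\lim}(\varphi)$ is the sum of $Y_0^\tau(K_t\varphi)$, whose time derivative is bounded in $L^2$, and a fixed continuous Gaussian process.

Along any subsequence on which both families converge, their limits coincide by (6.3). The same holds with weight $1$. Testing against $F$ and subtracting gives (1.2). ∎

## 7 Large time behaviour of the diffusivity and of the second-class particle

*Proof of Theorem 1.1.* Let $\varphi$ be a real Schwartz function with $\hat\varphi$ supported in $|k|\le1/\ell$. All error terms below are uniform in $\varphi$. Let $f_t=J_t\varphi$, and let $M$ be its Dynkin martingale. Then
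$$\mathbf EM_1^2=-2\tau\int_0^1\langle f_t,Lf_t\rangle\,dt\asymp\tau\int_0^1\mathcal D(f_t)\,dt.$$

The linear part of $f_t$ is $IU_t\varphi$. So (5.1) gives
$$\|f_t\|^2=\|\varphi\|^2+o(\|\nabla\varphi\|^2),\qquad\tau\|f_t\|_+^2\le\tau\mathcal D(f_t)+\|\nabla\varphi\|^2.$$
Pairing (5.2) with $f_t$ and integrating over $[0,1]$ therefore yields
$$\mathbf EM_1^2=\langle\nabla\varphi,D^{\lim}\nabla\varphi\rangle+o(1)\,\|\nabla\varphi\|\big(\|\nabla\varphi\|+(\mathbf EM_1^2)^{1/2}\big).$$

We also have $\|\mathcal L^{\lim}\varphi\|=o(\|\nabla\varphi\|)$. By Proposition 5.1 and (6.1), $Y_1^\tau(\varphi)-Y_0^\tau(\varphi)-M_1$ has $L^2$-norm $o(\|\nabla\varphi\|)$. Hence
$$\mathbf E\big(Y^\tau_1(\varphi)-Y^\tau_0(\varphi)\big)^2=(1+o(1))\int|\hat\varphi(k)|^2\,k^TD^{\lim}k\,dk.$$

Conservation of particles gives $\sum_xS(\tau,x)=1$. By the sampling theorem, the left side equals
$$2\int|\hat\varphi(k)|^2\sum_xS(\tau,x)\Big(1-\cos\big(k\cdot\Sigma_\tau^{-1}(x-\tau v)\big)\Big)\,dk.$$
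For fixed $\tau$, $S(\tau,x)$ decays exponentially in $x$, by finite speed of propagation [Lig85]. Concentrate $\hat\varphi$ near $\pm sa$ for a unit vector $a$, and let $s\to0$. We obtain
$$a^T\Sigma_\tau^{-1}\,\tau D(\tau)\,\Sigma_\tau^{-1}a=(1+o(1))\,a^TD^{\lim}a,$$
which proves the theorem. ∎

*Proof of Corollary 1.3.* For ASEP, $D_0=\sum_zr(z)zz^T$ and
$$W_{\ge2}=-\kappa\sum_zr(z)\,z\,\sigma_0\sigma_z\simeq-W^*_{\ge2}.$$
Let $w=\mathfrak f\cdot W_{\ge2}$ and $\psi_{\mathfrak f}=\mathfrak f\cdot\psi$. Since $\|w+L\psi_{\mathfrak f}\|_*\to0$,
$$D_\perp-\mathfrak f^TD_0\mathfrak f=2\lim\langle\!\langle w,\psi_{\mathfrak f}\rangle\!\rangle=-2\lim\langle\!\langle\psi_{\mathfrak f},L\psi_{\mathfrak f}\rangle\!\rangle\asymp\lim\bar{\mathcal D}(\psi_{\mathfrak f}).$$
This is nonnegative, and it vanishes if $w\simeq0$.

Conversely, suppose that it vanishes. Then for every $g\in\mathcal C$,
$$\langle\!\langle g,w\rangle\!\rangle=-\lim\langle\!\langle L^*g,\psi_{\mathfrak f}\rangle\!\rangle=0,$$
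so $w\simeq0$. Since $\bar w(\{0,z\})=-\kappa(r(z)-r(-z))\,\mathfrak f\cdot z$, item 1 follows.

For item 2, the basic coupling gives $\mathbf P(X_t=x)=S(t,x)$ [Lig85]. Let $\chi_\tau$ be the characteristic function of $\Sigma_\tau^{-1}(X_\tau-\tau v)$. For test functions with compactly supported Fourier transforms, (6.2) gives
$$\int\overline{\hat\varphi_1}\,\hat\varphi_2\,\chi_\tau\,dk=\mathbf E\big[Y_0^\tau(\varphi_1)Y_1^\tau(\varphi_2)\big]\to\int\overline{\hat\varphi_1}\,\hat\varphi_2\,e^{-k^TD^{\lim}k/2}\,dk.$$
By Theorem 1.1, the functions $\chi_\tau$ are equicontinuous. They therefore converge pointwise to $e^{-k^TD^{\lim}k/2}$. ∎
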